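\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,esint}

\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sign}{sign}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\en}{\mathcal{E}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{propo}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{On the H\"older continuity of solutions to stochastic parabolic equations with measurable gradient noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Solutions of stochastic equations modelled on
$$du=\dv\big(a\,|u|^{m-1}|Du|^{p-2}Du\big)\,dt+V\,\big(|u|^{m-1}|Du|^p\big)^{\frac12}\,dW,\qquad a-\tfrac12V^2\geqslant K_1>0,$$
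with bounded, measurable, adapted coefficients are shown to be almost surely locally H\"older continuous if
$$p\geqslant2\quad\text{and}\quad m\geqslant1.$$
The case $p=2$, $m=1$ is the De Giorgi--Nash--Moser theorem for equations with rough transport noise. For $m=1$ and every $1<p<2$ the statement is false. The main tool is an integral Harnack type inequality in thin cylinders.
\end{abstract}

\section{Introduction and main results}

The subject of this paper is the interior regularity of solutions, of arbitrary sign, to the It\^o equation
\begin{equation}\label{eq}
du=(\dv\mathbf A+f)\,dt+\mathbf g\cdot dW\quad\text{in}\quad\Omega_T:=\Omega\times(0,T).
\end{equation}
Here $\Omega\subset\R^N$ is open, and $W=(W^j)_{j\geqslant1}$ are independent Brownian motions with respect to a complete, right-continuous filtration $(\mathcal F_t)$. The fields $\mathbf A$, $f$, $\mathbf g$ are progressively measurable, with values in $\R^N$, $\R$, $\ell^2$. They may depend on $u$ and $Du$ in any way, subject to
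\begin{equation}\label{str}
\begin{cases}
\mathbf A\cdot Du-\frac12|\mathbf g|^2\geqslant K_1\,\en-\varphi,\qquad \en:=|u|^{m-1}|Du|^p,\\[2pt]
|\mathbf A|\leqslant|u|^{\frac{m-1}p}\big(K_2\,\en+\varphi\big)^{\frac{p-1}p},\qquad |f|\leqslant K_2\,\en^{\frac{p-1}p}+\varphi.
\end{cases}
\end{equation}
The constants $K_1$, $K_2$ are positive. The field $\varphi\geqslant0$ is progressively measurable, and almost surely
$$\varphi\in L^s\big(0,T;L^s_{loc}(\Omega)\big),\qquad 1+\frac Np<s<\infty.$$
The first line of \eqref{str} is the usual condition of stochastic parabolicity. It allows the noise to be as strong as the diffusion at every scale. By the data we mean $N,p,m,s,K_1,K_2$. The letter $\gamma$ stands for various positive constants determined by the data, and any further dependence is indicated.

Solutions are defined in Section \ref{sec:sol}. For $m=1$ they are the usual weak solutions. For $m>1$ the definition includes the entropy inequalities.

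\begin{theorem}\label{th1}
Let $p\geqslant2$ and $m\geqslant1$. There is $\beta\in(0,\frac12)$, depending only on the data, such that every local weak solution to \eqref{eq}, \eqref{str} is almost surely locally H\"older continuous in $\Omega_T$ with exponent $\beta$.

Moreover, suppose that $\overline{B_2(0)}\subset\Omega$ and $T\geqslant3$. Let $G_0$ be the event that $|u|\leqslant1$ in $B_2(0)\times(0,3)$ and $\|\varphi\|_{L^s(B_2(0)\times(0,3))}\leqslant1$. Then
\begin{equation}\label{mom}
\E\Big(\one_{G_0}\,[u]^{\frac1{2\beta}}_{C^\beta(B_1(0)\times(1,2))}\Big)\leqslant\gamma.
\end{equation}
\end{theorem}

Without noise, bounded solutions with $m=1$ are H\"older continuous for all $p>1$, see \cite{DiB}. With noise, the restriction on $p$ is necessary.

\begin{theorem}\label{th2}
Let $m=1$, $1<p<2$ and $N\geqslant1$. There is a bounded local weak solution to \eqref{eq}, \eqref{str} in $\R^N\times(0,T)$, with $f=\varphi=0$ and one Brownian motion, which almost surely has no continuous representative.
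\end{theorem}

Except in Section \ref{sec:ex}, we assume from now on that $p\geqslant2$ and $m\geqslant1$. Put
$$\bar p:=m+p-1,\qquad\kappa:=p-\frac{N+p}s>0.$$
Theorem \ref{th1} rests on a reduction of oscillation that holds with high probability. To state it, take a ball $B_r:=B_r(x_0)\Subset\Omega$ and stopping times $\sigma\leqslant\tau\leqslant T$ such that
\begin{equation}\label{set}
r\leqslant1,\qquad\int_\sigma^\tau\!\!\int_{B_r}\varphi^s\,dx\,dt\leqslant1.
\end{equation}
An inequality on an empty cylinder is regarded as true.

\begin{propo}\label{pr}
For $l\geqslant1$ and $b\in(0,2^{-p})$ there is $\eta_0\in(0,\frac18)$, depending only on the data, $l$ and $b$, with the following property. Let $0<\eta\leqslant\eta_0$, $c\in\R$, $0<\omega\leqslant4$ and
$$\theta:=b\,(|c|+\omega)^{1-m}(\eta\omega)^{2-p}r^p.$$
Let $u$ be a local weak solution, and assume \eqref{set} and
$$r^\kappa\leqslant(\eta\omega)^{\bar p},\qquad\tau\leqslant\sigma+\theta,\qquad|u-c|\leqslant\omega\quad\text{in}\quad B_r\times(\sigma,\tau).$$
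Then, outside an event of probability at most $\gamma(l)\,b^l$, there is a choice of sign for which
\begin{equation}\label{red}
\pm(u-c)\leqslant\big(1-\tfrac23\eta\big)\omega\quad\text{in}\quad B_{r/4}\times\big(\sigma+\tfrac12\theta,\tau\big).
\end{equation}
\end{propo}

The basic example of \eqref{eq} is the linear equation with transport noise,
\begin{equation}\label{lin}
du=\dv(a\,Du)\,dt+\sum_jV_j\cdot Du\,dW^j,\qquad a\xi\cdot\xi-\frac12\sum_j(V_j\cdot\xi)^2\geqslant K_1|\xi|^2,
\end{equation}
with bounded, progressively measurable coefficients. For uniformly parabolic equations whose noise does not involve $Du$, H\"older continuity was proved by Debussche, de Moor and Hofmanov\'a \cite{DMH} and by Hsu, Wang and Wang \cite{HWW}. For \eqref{lin}, Dareiotis and Gerencs\'er \cite{DG} obtained local boundedness, a weak Harnack inequality in probability, and almost sure continuity at each fixed point. Their null set depends on the point, so this does not give continuous sample functions. The latest work on the question known to us is that of Agresti, Sauerbrey and Veraar \cite{ASV}. They describe H\"older continuity under transport noise as an open problem, and prove it when the $V_j$ are regular enough in $x$ to be removed by a stochastic flow. Theorem \ref{th1} settles the interior problem for measurable $V_j$.

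The theorem also covers the stochastic $p$-Laplace equation ($m=1$) and the stochastic porous medium equation ($p=2$). The corresponding deterministic theory can be found in \cite{DiB,PV}. For stochastic equations of porous medium type there are supremum estimates \cite{DGe}, Sobolev estimates \cite{BGW}, and continuity for linear multiplicative noise, which can be transformed away \cite{Ge}. We know of no earlier H\"older estimate for degenerate equations with general noise.

The idea of the proof comes from Skrypnik's work \cite{S} on deterministic doubly nonlinear equations. There the cylinder is shortened in time by a small factor $b$, and an integral Harnack inequality is applied to the deviation of the solution from an extreme level. The error in that inequality is a power of $b$. In the supercritical range it is smaller than the threshold $b^{N/p}$ of the De Giorgi lemma, so one time level controls the whole cylinder. Related uses of integral Harnack inequalities appear in \cite{VV,CHSSY}, and the critical cases are treated in \cite{CHSL}.

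We need a stochastic inequality of this kind. Fix a sign, $\mu\in\R$, $0<k\leqslant4$ and $b\in(0,1)$. Set
$$v:=\pm\frac{u-\mu}k,\qquad\Theta=\Theta(\mu,k,r):=(|\mu|+k)^{1-m}k^{2-p}r^p,$$
and suppose that
\begin{equation}\label{thin}
r^\kappa\leqslant k^{\bar p},\qquad\tau\leqslant\sigma+b\,\Theta,\qquad v\leqslant1\quad\text{in}\quad B_r\times(\sigma,\tau).
\end{equation}

\begin{theorem}\label{th3}
Let $u$ be a local weak solution satisfying \eqref{set} and \eqref{thin}. For every $l\geqslant1$,
\begin{equation}\label{har}
\E\Big(\sup_{\sigma<t<\tau}\fint_{B_{3r/4}\times\{t\}}\big(v-\tfrac19\big)_+^2\,dx\Big)^{\frac12}\leqslant\gamma(l)\big(\E I_0^{\frac12}+b^l\big),\qquad I_0:=\one_{\{\sigma<\tau\}}\fint_{B_r\times\{\sigma\}}v_+^2\,dx.
\end{equation}
\end{theorem}

\begin{remark}
Unlike the inequalities of \cite{S}, estimate \eqref{har} runs only forward in time and loses a fraction of the level. In return, its error is an arbitrary power of $b$.
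\end{remark}

The stochastic De Giorgi lemma has a threshold that is polynomial in $b$ and in the probability of failure. The error in \eqref{har} lies far below it, and this makes the probability of failure very small.

\begin{theorem}\label{th4}
Let $u$ be a local weak solution satisfying \eqref{set} and \eqref{thin}. For every $l\geqslant1$ there is $l'$, depending only on the data and $l$, such that each of the following conclusions holds outside an event of probability at most $\gamma(l)\,b^l$.
\begin{itemize}
\item[(i)] If $I_0\leqslant b^{l'}$ almost surely, then $v\leqslant\frac13$ in $B_{r/2}\times(\sigma+\frac14b\Theta,\tau)$.
\item[(ii)] If $I_0=0$ almost surely, then $v\leqslant\frac13$ in $B_{r/2}\times(\sigma,\tau)$.
\end{itemize}
\end{theorem}

Part (i) and a logarithmic estimate give Proposition \ref{pr}. Deterministic arguments of this type go back to \cite{DiB}, see also \cite{GSV}. For \eqref{lin}, the proposition is close to the weak Harnack inequality of \cite{DG}.

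The main difficulty is the iteration. Nested cylinders share their last moments, so one fluctuation of the noise may spoil the reduction at many scales. We therefore use disjoint time intervals, and carry from each to the next a bound on $u$ that grows slowly in space. Such bounds are familiar from nonlocal equations, see for example \cite{CCV}. By part (ii), the probability of losing $j$ scales in one step is at most $\gamma(l)(2^{-j}b)^l$. Since $l$ is arbitrary, this is small enough to be summed over all cylinders of all sizes.

Section \ref{sec:pre} contains the definition of solution, the energy estimates and the De Giorgi lemma. Proposition \ref{pr} is proved in Section \ref{sec:pr}, Theorem \ref{th1} in Section \ref{sec:hol}, and Theorem \ref{th2} in Section \ref{sec:ex}. Theorems \ref{th3} and \ref{th4} are proved in Appendix A, and local boundedness in Appendix B. Both appendices rely only on Section \ref{sec:pre}.

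\section{Preliminaries}\label{sec:pre}

\subsection{Notation}

Suprema and oscillations over balls and cylinders are essential ones, and $\fint$ is the mean value. We write
$$\epsilon:=\frac\kappa{N+p}=1-\frac1s-\frac N{N+p}>0.$$
For a ball $B$, an interval $I$, a number $\varrho>0$ and $w\in L^p(I;W^{1,p}_0(B))$ we have the embedding
\begin{equation}\label{emb}
\int_I\!\int_B|w|^{p+\frac{p\varrho}N}\,dx\,dt\leqslant\gamma(\varrho)\Big(\sup_{t\in I}\int_B|w|^\varrho\,dx\Big)^{\frac pN}\int_I\!\int_B|Dw|^p\,dx\,dt.
\end{equation}
For $\varrho\geqslant1$ see \cite[Chapter I, Proposition 3.1]{DiB}. For $\varrho<1$ it follows from the Gagliardo--Nirenberg inequality with the $L^1$ norm, by interpolating that norm between $L^\varrho$ and $L^{p+p\varrho/N}$.

\subsection{Notion of Solution}\label{sec:sol}

Let $\Psi(z):=\int_0^z|y|^{\frac{m-1}p}dy$. Consider an adapted process $u$ such that almost surely
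$$u\in C\big([0,T];L^2_{loc}(\Omega)\big),\qquad\Psi(u)\in L^p\big(0,T;W^{1,p}_{loc}(\Omega)\big).$$
Put $Du:=|u|^{-\frac{m-1}p}D\Psi(u)$ where $u\ne0$, and $Du:=0$ elsewhere. Then $\en=|D\Psi(u)|^p$, and for $m=1$ this is the usual gradient. By \eqref{emb} with $\varrho=2p/\bar p$,
\begin{equation}\label{int}
u\in L^{p_*}\big(0,T;L^{p_*}_{loc}(\Omega)\big),\qquad p_*:=\bar p+\frac{2p}N>\frac s{s-1}.
\end{equation}

We call $u$ a \emph{local weak solution} to \eqref{eq}, \eqref{str} if the following holds. For every convex $h\in C^2(\R)$ with bounded $h''$ and every non-negative $\zeta\in C^1_0(\Omega)$, almost surely, for all $0\leqslant t_1<t_2\leqslant T$,
\begin{multline}\label{ent}
\int h(u)\zeta\,dx\Big|_{t_1}^{t_2}+\int_{t_1}^{t_2}\!\!\int h''(u)\Big(\mathbf A\cdot Du-\frac12|\mathbf g|^2\Big)\zeta\,dx\,dt\\
\leqslant\int_{t_1}^{t_2}\!\!\int h'(u)\big(f\zeta-\mathbf A\cdot D\zeta\big)\,dx\,dt+\int_{t_1}^{t_2}\Big(\int h'(u)\,\mathbf g\,\zeta\,dx\Big)\cdot dW.
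\end{multline}
Conditions \eqref{str} give $|\mathbf A\cdot Du|+|\mathbf g|^2\leqslant\gamma(\en+\varphi)$. Together with \eqref{int}, this shows that all terms are well defined.

The choices $h(z)=\pm z$ give \eqref{eq} in the sense of distributions. For $m=1$ the converse is true. Indeed, mollify \eqref{eq} in $x$, apply It\^o's formula at each point, multiply by $\zeta$ and integrate. The mollifications of $u$, $Du$, $\mathbf A$, $\mathbf g$, $f$ converge locally in $L^{p_*}$, $L^p$, $L^{p/(p-1)}$, $L^2$, $L^{p/(p-1)}+L^s$, respectively, and the limit is \eqref{ent} with equality. For $m>1$, \eqref{ent} is an entropy formulation in the spirit of \cite{DGG}.

\begin{remark}\label{rem}
We use three elementary facts.

(a) The process $-u$ is a solution with the same data.

(b) The sets $\{w:|\{\pm(w-\mu)>0\}|\leqslant\nu\}$, $\nu\geqslant0$, are closed in $L^2(B)$. Hence the times at which $u$ first enters or leaves them are stopping times. Also, a bound on $u$ that holds almost everywhere in a cylinder holds on each of its time levels.

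(c) Let $G\in\mathcal F_{t_1}$ and $\PP(G)>0$. Then $u$ is a solution on $[t_1,T]$ under $\PP(\,\cdot\,|\,G)$. Thus all estimates with $\sigma\geqslant t_1$ may be applied under this measure.
\end{remark}

\subsection{Probabilistic Lemmas}

Let $X$ and $R$ be non-negative, continuous, adapted processes, with $R$ non-decreasing. We write $X\preceq R$ if $X\leqslant R+M$ for some continuous local martingale $M$ starting from zero. A star denotes the supremum over time. The first lemma is due to Lenglart \cite{Le}, see also \cite[Chapter IV, \S4]{RY}.

\begin{lemma}\label{leng}
If $X\preceq R$, then for all $y,z>0$
$$\PP(X^*>z,\ R^*\leqslant y)\leqslant\frac yz,\qquad\E(X^*)^{\frac12}\leqslant3\,\E(R^*)^{\frac12}.$$
\end{lemma}

The second lemma replaces the usual fast geometric convergence. Iterations in probability of this kind were used in \cite{HWW}.

\begin{lemma}\label{geo}
Let $C,K\geqslant1$. For $i\geqslant0$ let $S_i$ be non-negative, continuous, adapted and non-decreasing, and suppose that
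$$X_i\preceq K\,C^{i+1}S_i^{1-\frac1s},\qquad S_{i+1}^*\leqslant C^{i+1}(X_i^*)^{\frac{N+p}N}.$$
Then $\PP(S_0^*\leqslant y,\ S_i^*\not\to0)\leqslant\gamma(C)\,K\,y^\epsilon$ for every $y>0$.
\end{lemma}

\begin{proof}
Let $y_i:=y\,\Gamma^{-i}$, where $\Gamma^\epsilon=2C^2$. On the event in question there is an $i$ with $S_i^*\leqslant y_i$ and $S_{i+1}^*>y_{i+1}$. The latter inequality forces $X_i^*>C^{-i-1}y_{i+1}^{N/(N+p)}$. By Lemma \ref{leng}, for a given $i$ this has probability at most
$$K\,C^{2i+2}\,y_i^{1-\frac1s}\,y_{i+1}^{-\frac N{N+p}}\leqslant K\,C^2\,\Gamma\,2^{-i}y^\epsilon.$$
It remains to sum over $i$.
\end{proof}

\subsection{Local Energy Estimates}

\begin{lemma}\label{ener}
Let $u$ be a local weak solution, $B_r\Subset\Omega$, and let $\sigma\leqslant\tau\leqslant T$ be stopping times. Let $h\geqslant0$ be admissible in \eqref{ent}, or let $h(z)=(\pm(z-\mu))_+^2$ with $h''=2\cdot\one_{\{\pm(z-\mu)>0\}}$. Suppose that $|h'(u)|\leqslant d\,h''(u)$ in $B_r\times(\sigma,\tau)$ for a function $d=d(u)\geqslant0$. Let $\zeta=\zeta_1(x)\zeta_2(t-\sigma)$, where $\zeta_1\in C^1_0(B_r)$ and $\zeta_2\in C^1(\R)$ take values in $[0,1]$. Then for $\sigma\leqslant t\leqslant\tau$
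\begin{multline}\label{en}
\int_{B_r\times\{t\}}h(u)\zeta^p\,dx+\frac{K_1}2\int_\sigma^t\!\!\int_{B_r}h''(u)\,\en\,\zeta^p\leqslant\int_{B_r\times\{\sigma\}}h(u)\zeta^p\,dx+\int_\sigma^t\!\!\int_{B_r}h(u)\,|\partial_t\zeta^p|\\
+\gamma\int_\sigma^t\!\!\int_{B_r}h''(u)\Big[|u|^{m-1}d^p|D\zeta|^p+\big(d^p+(1+d)\varphi\big)\zeta^p\Big]+M_t,
\end{multline}
where $M$ is a continuous local martingale that vanishes up to time $\sigma$.
\end{lemma}

\begin{proof}
Inequality \eqref{ent} extends to $h(z)=(\pm(z-\mu))_+^2$ by dominated convergence, on approximating $h''$ from below by continuous functions. It says that $\int h(u)\zeta_1^p\,dx$ is the sum of the displayed integrals and a continuous non-increasing process. So we may insert the factor $\zeta_2^p$ by the product rule. By \eqref{str} and Young's inequality,
$$|h'(u)|\big(|f|\zeta^p+|\mathbf A||D\zeta^p|\big)\leqslant h''(u)\Big[\frac{K_1}2\en\zeta^p+\gamma|u|^{m-1}d^p|D\zeta|^p+\gamma\big(d^p+(1+d)\varphi\big)\zeta^p\Big].$$
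The first line of \eqref{str} now gives \eqref{en}.
\end{proof}

Under \eqref{set} and \eqref{thin} we have $\Theta\leqslant k^{2-\bar p}r^p\leqslant k^2$ and
$$(\Theta r^N)^{1-\frac1s}\leqslant k^{(2-\bar p)(1-\frac1s)}r^{N+\kappa}\leqslant\gamma k^2r^N.$$
Hence, by H\"older's inequality, every measurable $E\subset B_r\times(\sigma,\tau)$ satisfies
\begin{equation}\label{force}
\iint_E(1+\varphi)\,dx\,dt\leqslant|E|+|E|^{1-\frac1s}\leqslant\gamma\,k^2r^N\Big(\frac{|E|}{\Theta r^N}\Big)^{1-\frac1s}.
\end{equation}

\subsection{A De Giorgi Type Lemma}\label{sec:dg}

Assume \eqref{set} and \eqref{thin}. In this subsection and in Appendix A we use the variables $(x-x_0)/r$ and $(t-\sigma)/\Theta$, again denoted by $x$ and $t$, with the filtration $(\mathcal F_{\sigma+\Theta t})$. Thus $v\leqslant1$ in $B_1\times(0,\tau)$, and $\tau\leqslant b$.

Let $(a,\rho)$ be one of the pairs $(0,1)$, $(\frac29,\frac34)$. We first choose levels that avoid the degeneracy. We have $|u|=k|v-v_0|$, where $v_0:=\mp\mu/k$. There is $a_0\in\{a,a+\frac2{27}\}$ such that the interval $[a_0,a_0+\frac1{27}]$ is at distance at least $\frac1{54}$ from $v_0$. For $v$ in this interval, $|v_0|+1\leqslant|v-v_0|+2\leqslant109|v-v_0|$. Therefore
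\begin{equation}\label{nd}
|u|\geqslant\frac{|\mu|+k}{109}\quad\text{if }a_0\leqslant v\leqslant a_0+\tfrac1{27},\qquad|u|\leqslant|\mu|+k\quad\text{if }0\leqslant v\leqslant1.
\end{equation}
Set
$$a_i:=a_0+\frac{1-2^{-i}}{27},\qquad\rho_i:=\rho-\frac{1-2^{-i}}4,\qquad w_i:=\min\big\{(v-a_i)_+,\ a_{i+1}-a_i\big\}.$$
By \eqref{nd}, $w_i$ is a Lipschitz function of $\Psi(u)$. Take cutoff functions $\zeta_i$, supported in $B_{\rho_i}$ in space, with $\zeta_i=1$ in $B_{\rho_{i+1}}\times[t_{i+1},\infty)$ and $|D\zeta_i|\leqslant\gamma2^i$. We use two variants:
\begin{itemize}
\item[(I)] $t_i:=0$, and $\zeta_i$ does not depend on $t$;
\item[(II)] $t_i:=\frac b4(1-2^{-i})$, $\zeta_i=0$ for $t\leqslant t_i$, and $|\partial_t\zeta_i|\leqslant\gamma2^i/b$.
\end{itemize}
Define
\begin{align*}
S_i(t)&:=\big|\{v>a_i\}\cap\big(B_{\rho_i}\times(t_i,t\wedge\tau)\big)\big|,\\
X_i(t)&:=\one_{\{\tau>0\}}\int_{B_1\times\{t\wedge\tau\}}(v-a_i)_+^2\zeta_i^p\,dx+\int_0^{t\wedge\tau}\!\!\int_{B_1}|D(w_i\zeta_i)|^p.
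\end{align*}
Note that $S_i\leqslant|B_1|\,b$.

Apply Lemma \ref{ener} with $h(u)=k^2(v-a_i)_+^2$ and $d=k$, change variables, and divide by $k^2r^N$. By the definition of $\Theta$ and the first part of \eqref{nd}, the term with $\en$ is at least $\gamma^{-1}\iint|Dw_i|^p\zeta_i^p$. By the second part of \eqref{nd}, the term with $D\zeta_i$ is at most $\gamma2^{ip}S_i$. The same bound holds for $\iint w_i^p|D\zeta_i|^p$. The term with $\partial_t\zeta_i$ is at most $\gamma2^ib^{-1}S_i$, and by \eqref{force} the remaining space-time integral is at most $\gamma S_i^{1-1/s}$. Thus
\begin{equation}\label{dom}
X_i\preceq\gamma^{i+1}\big(I_0+S_i^{1-\frac1s}\big)\ \text{ in variant (I)},\qquad X_i\preceq\gamma^{i+1}b^{-1}S_i^{1-\frac1s}\ \text{ in variant (II)}.
\end{equation}
Next, $w_i^p\leqslant(v-a_i)_+^2$, and $w_i\zeta_i=2^{-i}/54$ on the set measured by $S_{i+1}$. So \eqref{emb} with $\varrho=p$ gives
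\begin{equation}\label{gain}
S_{i+1}^*\leqslant\gamma^{i+1}(X_i^*)^{\frac{N+p}N}.
\end{equation}

\begin{lemma}\label{dg}
Let $S:=|\{v>\frac29\}\cap(B_{3/4}\times(0,\tau))|$ and $Q:=B_{1/2}\times(\frac b4,\tau)$. For every $y>0$,
$$\PP\Big(S\leqslant y,\ \big|Q\cap\{v>\tfrac13\}\big|>0\Big)\leqslant\gamma\,b^{-1}y^\epsilon.$$
If $I_0=0$ almost surely, the same is true with $Q:=B_{1/2}\times(0,\tau)$.
\end{lemma}

\begin{proof}
Take $(a,\rho)=(\frac29,\frac34)$. Use variant (II) for the first assertion and variant (I) for the second. Then $S_0^*\leqslant S$, and $S_i^*\geqslant|Q\cap\{v>\frac13\}|$ for all $i$. By \eqref{dom} and \eqref{gain}, Lemma \ref{geo} applies with $K=b^{-1}$.
\end{proof}

\section{Proof of Proposition \ref{pr}}\label{sec:pr}

Replacing $u$ by $-u$ if necessary, we assume that $c\geqslant0$. Put $\mathcal M:=c+\omega$.

We choose two levels with the same intrinsic time. The upper one is given by
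$$k_+:=\eta\omega,\qquad\mu_+:=\mathcal M-k_+.$$
For the lower one, consider the continuous function $H(k):=(|c-\omega+k|+k)^{m-1}k^{p-2}$. It satisfies
$$H(\eta\omega)\leqslant\mathcal M^{m-1}(\eta\omega)^{p-2}\leqslant H(\omega).$$
Choose $k_-\in[\eta\omega,\omega]$ at which $H$ takes the middle value, and put $\mu_-:=c-\omega+k_-\leqslant c$. Then
\begin{equation}\label{same}
\theta=b\,\Theta(\mu_\pm,k_\pm,r)=2^pb\,\Theta(\mu_\pm,k_\pm,r/2),\qquad\pm(u-\mu_\pm)\leqslant k_\pm\quad\text{in}\quad B_r\times(\sigma,\tau).
\end{equation}

Let $\nu:=(2^pb)^{l'}$, with $l'$ from Theorem \ref{th4}. Consider the two conditions
\begin{equation}\label{small}
\big|B_{r/2}\cap\{\pm(u(\cdot,t)-\mu_\pm)>0\}\big|\leqslant\nu\,|B_{r/2}|.
\end{equation}
Let $\varsigma$ be the minimum of $\tau$ and the first time $t\geqslant\sigma$ at which one of them holds. By Remark \ref{rem}, $\varsigma$ is a stopping time, and if $\varsigma<\tau$, then one of the conditions holds at $t=\varsigma$. The two alternatives are
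$$\varsigma\leqslant\sigma+\tfrac14\theta\qquad\text{and}\qquad\varsigma>\sigma+\tfrac14\theta.$$

\subsection{The First Alternative}

Let $G_\pm\in\mathcal F_\varsigma$ be the event that $\varsigma<\tau$ and \eqref{small} holds at $t=\varsigma$ with the given sign. Let $\tau_\pm$ be the stopping time equal to $\tau$ on $G_\pm$ and to $\varsigma$ elsewhere. By \eqref{same} and \eqref{small}, Theorem \ref{th4}(i) applies with
$$\mu_\pm,\ k_\pm,\ r/2,\ 2^pb,\ \varsigma,\ \tau_\pm\qquad\text{in place of}\qquad\mu,\ k,\ r,\ b,\ \sigma,\ \tau.$$
Hence on $G_\pm$, outside an event of probability at most $\gamma(l)b^l$,
$$\pm(u-c)\leqslant\omega-\tfrac23k_\pm\leqslant\big(1-\tfrac23\eta\big)\omega\quad\text{in}\quad B_{r/4}\times\big(\varsigma+\tfrac14\theta,\tau\big).$$
Under the first alternative this gives \eqref{red} if $\varsigma<\tau$. If instead $\varsigma=\tau$, the cylinder in \eqref{red} is empty.

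\subsection{The Second Alternative}

We show that this alternative is unlikely when $\eta$ is small. Put $L:=\log\frac1{4\eta}\geqslant\log2$. Define $h$ on $[c-\omega,\mathcal M]$ by
$$h''(z)=(\mathcal M-z+\eta\omega)^{-p},\qquad h(c-\omega)=h'(c-\omega)=0,$$
and extend $h''$ continuously by constants. On this interval,
$$0\leqslant h'\leqslant d\,h'',\qquad d(z):=\mathcal M-z+\eta\omega\leqslant12,\qquad h''d^p=1.$$
Since $p\geqslant2$, we also have
\begin{equation}\label{hb}
0\leqslant h\leqslant(\eta\omega)^{2-p}\int_{c-\omega}^{\mathcal M}\frac{dz}{d(z)}\leqslant\gamma\,(\eta\omega)^{2-p}L.
\end{equation}

Apply Lemma \ref{ener} between $\sigma$ and $\varsigma$, on the event $\{\sigma<\varsigma\}$, with $\zeta=\zeta(x)$ equal to $1$ in $B_{r/2}$ and $|D\zeta|\leqslant\gamma/r$. The initial term is bounded by \eqref{hb}. The term with $D\zeta$ is at most
$$\gamma\,\mathcal M^{m-1}r^{N-p}\theta\leqslant\gamma\,(\eta\omega)^{2-p}r^N.$$
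The lower order term has the same bound, by $h''\leqslant(\eta\omega)^{-p}$ and \eqref{force} for $\mu_+,k_+,r$. Localizing the martingale and taking expectations, we obtain
\begin{equation}\label{log}
\E\int_\sigma^\varsigma\!\!\int_{B_{r/2}}h''(u)\,\en\,dx\,dt\leqslant\gamma\,(\eta\omega)^{2-p}L\,r^N.
\end{equation}

Now let $\psi:=\big(\log\frac\omega{2d(u)}\big)_+$. It vanishes unless $u>c+\frac\omega2\geqslant\frac{\mathcal M}2$. Hence $\psi$ is a Lipschitz function of $\Psi(u)$, and
$$\mathcal M^{m-1}|D\psi|^p\leqslant\gamma\,h''(u)\,\en.$$
Moreover, $\psi=0$ where $u<\mu_-$, and $\psi\geqslant L$ where $u>\mu_+$. For $\sigma<t<\varsigma$ each of these two sets occupies more than the fraction $\nu$ of $B_{r/2}$. On at least one of them $\psi$ differs from its mean over $B_{r/2}$ by at least $L/2$. The Poincar\'e inequality gives
$$\int_{B_{r/2}\times\{t\}}|D\psi|^p\,dx\geqslant\gamma^{-1}\nu\,L^p\,r^{N-p}\quad\text{for almost all }t\in(\sigma,\varsigma).$$
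Inserting this into \eqref{log} and using Markov's inequality, we find
\begin{equation}\label{second}
\PP\big(\varsigma>\sigma+\tfrac14\theta\big)\leqslant\frac4\theta\,\E(\varsigma-\sigma)\leqslant\frac\gamma{b\,\nu\,L^{p-1}}.
\end{equation}

\subsection{Proof of Proposition \ref{pr} Concluded}

The number $\nu$ does not depend on $\eta$. Choose $\eta_0$ so small that the right-hand side of \eqref{second} is at most $b^l$ for $\eta\leqslant\eta_0$. The exceptional events of the two alternatives then have total probability at most $\gamma(l)b^l$. \qed

\section{H\"older Continuity, Proof of Theorem \ref{th1}}\label{sec:hol}

We begin with \eqref{mom}. Write $\mathcal B:=B_2(0)$ and
$$\bar\tau:=3\wedge\inf\Big\{t\geqslant0:\ \|u(\cdot,t)\|_{L^\infty(\mathcal B)}>1\ \text{ or }\ \int_0^t\!\!\int_{\mathcal B}\varphi^s>1\Big\}.$$
Then $\bar\tau=3$ on $G_0$.

\subsection{Choice of the Constants}

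Define $\lambda$, $\Lambda$ and $l$, which depend only on the data, by
$$\lambda:=2^{1-m-8p},\qquad2^{1-\Lambda}=\lambda^{N+2},\qquad l:=\Lambda+1.$$
The number $b\in(0,2^{-p})$ will be fixed after \eqref{step}, in terms of the data alone. Given $b$, take $\eta_0$ from Proposition \ref{pr} and choose $\alpha>0$ with
\begin{equation}\label{alpha}
\eta:=9\alpha\leqslant\eta_0,\qquad\alpha\bar p\leqslant\min(1,\kappa).
\end{equation}
Put $q:=\Lambda/\alpha$. Finally, choose $\theta_0\in(0,1)$ so small that
$$\rho_0:=2\big(5^{\bar p-2}\theta_0/b\big)^{\frac1p}\quad\text{satisfies}\quad\rho_0^\kappa\leqslant\alpha^{\bar p}.$$
Until $b$ is fixed, the constants $\gamma$ do not depend on $b$, $\alpha$ or $\theta_0$.

Fix $x_0\in B_1(0)$ and $\hat t\in[1,3]$, and let $t_n:=\hat t-\theta_0\lambda^n$. Balls are centred at $x_0$. For $\omega>0$ and an integer $j$ write
$$\omega^{(j)}:=2^{\alpha j}\omega.$$
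We say that $u(\cdot,t)$ is \emph{enclosed} by $(c,\omega,r)$ if
\begin{equation}\label{encl}
|u(\cdot,t)-c|\leqslant\omega^{(j-2)}\quad\text{in}\quad B_{2^jr}\cap\mathcal B\qquad\text{for all }j\geqslant0.
\end{equation}
This property is preserved when $r$ decreases. If $t<\bar\tau$, it is also preserved when $c$ is replaced by the nearest point of $[-1,1]$, and it holds automatically for $|c|\leqslant1$, $\omega=4$.

\subsection{Reduction of Oscillation on Successive Time Intervals}

\begin{lemma}\label{iter}
There are $\mathcal F_{t_n}$-measurable random variables $c_n$, $\omega_n$, taking countably many values, with $|c_n|\leqslant1$ and $4\cdot2^{-\alpha n}\leqslant\omega_n\leqslant4$, that have the following properties. Define $r_n$ by
\begin{equation}\label{rn}
\theta_0\lambda^n=b\,(|c_n|+\omega_n)^{1-m}(\eta\omega_n)^{2-p}r_n^p.
\end{equation}
\begin{itemize}
\item[(a)] If $\bar\tau>t_n$, then $u(\cdot,t_n)$ is enclosed by $(c_n,\omega_n,r_n)$.
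\item[(b)] If $\bar\tau>t_{n+1}$, then the oscillation of $u$ in $B_{r_n}\times(t_n,t_{n+1})$ is at most $4\omega_{n+1}$.
\item[(c)] $\E\big(\omega_n^q\,\one_{\{\bar\tau>t_n\}}\big)\leqslant4^q\lambda^{(N+2)n}$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $(c_0,\omega_0):=(0,4)$. For every $n$ we use the same values on $\{\bar\tau\leqslant t_n\}$. Suppose that $c_n,\omega_n$ have been constructed. Fix an event
$$G=\{\bar\tau>t_n,\ c_n=c,\ \omega_n=\omega\}$$
of positive probability, and work under $\PP_G:=\PP(\,\cdot\,|\,G)$. On $G$ the radius $r:=r_n$ is constant. Write $\theta:=\theta_0\lambda^n=\hat t-t_n$.

\smallskip
\emph{Step 1: the relevant balls are small.} Let $j\geqslant0$ and $\omega^{(j)}\leqslant4$. Since $\omega^{(j)}\geqslant4\cdot2^{\alpha(j-n)}$, we have $j\leqslant n$. By \eqref{rn}, $2^{j+1}r\leqslant\rho_02^{j-n}$. Hence, by \eqref{alpha} and the choice of $\rho_0$,
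\begin{equation}\label{adm}
2^{j+1}r<1,\qquad(2^{j+1}r)^\kappa\leqslant\alpha^{\bar p}\,2^{\alpha\bar p(j-n)}\leqslant\big(\alpha\omega^{(j)}\big)^{\bar p}.
\end{equation}
In particular, $B_{2^{j+1}r}\subset\mathcal B$.

\smallskip
\emph{Step 2: few scales are lost.} For $j\geqslant0$ define
$$\tau_j:=\bar\tau\wedge\hat t\wedge\inf\big\{t\geqslant t_n:\ \|u(\cdot,t)-c\|_{L^\infty(B_{2^jr}\cap\mathcal B)}>\omega^{(j)}\big\}.$$
If $\omega^{(j)}\geqslant2$, then $\tau_j=\bar\tau\wedge\hat t$. Suppose that $\omega^{(j)}<2$, and put
$$\mu:=c\pm\omega^{(j-1)},\qquad k:=\omega^{(j+1)}-\omega^{(j-1)}.$$
Then
$$\alpha\omega^{(j)}\leqslant k\leqslant2\alpha\omega^{(j)},\qquad\omega^{(j-1)}+\tfrac13k\leqslant\omega^{(j)},\qquad|\mu|+k\leqslant2^{\alpha(j+1)}(|c|+\omega).$$
In particular $k\leqslant2^{\alpha(j+1)}\eta\omega$, and \eqref{rn} gives
$$\Theta(\mu,k,2^{j+1}r)\geqslant2^{(j+1)(p-\alpha(\bar p-2))}\,\frac\theta b\geqslant2^j\,\frac\theta b.$$
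Together with \eqref{adm}, this shows that \eqref{set} and \eqref{thin} hold in $B_{2^{j+1}r}\times(t_n,\tau_{j+1})$, with $2^{-j}b$ in place of $b$. By \eqref{encl} at time $t_n$, we have $I_0=0$.

Apply Theorem \ref{th4}(ii) with both signs. Outside an event of probability at most $\gamma(2^{-j}b)^l$ we get $|u-c|\leqslant\omega^{(j)}$ in $B_{2^jr}\times(t_n,\tau_{j+1})$, and hence $\tau_j\geqslant\tau_{j+1}$.

On $\{\bar\tau>t_{n+1}\}$ let $J$ be the largest $j\geqslant0$ with $\tau_j\leqslant t_{n+1}$, and let $J:=-1$ if there is none. If $J=j\geqslant0$, then $\omega^{(j)}<2$ and $\tau_j<\tau_{j+1}$. Therefore
\begin{equation}\label{tail}
\PP_G(\bar\tau>t_{n+1},\ J=j)\leqslant\gamma\,(2^{-j}b)^l,\qquad j\geqslant0.
\end{equation}
By the definition of $J$,
\begin{equation}\label{kept}
|u-c|\leqslant\omega^{(j)}\quad\text{in}\quad(B_{2^jr}\cap\mathcal B)\times[t_n,t_{n+1}]\qquad\text{for all }j\geqslant J+1.
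\end{equation}

\smallskip
\emph{Step 3: the new enclosure.} We continue on $\{\bar\tau>t_{n+1}\}$. Call the step \emph{successful} if $J=-1$ and, for one of the signs,
\begin{equation}\label{succ}
\pm\big(u(\cdot,t_{n+1})-c\big)\leqslant(1-6\alpha)\,\omega\quad\text{in}\quad B_{r/4}.
\end{equation}
If both signs are possible, we take the upper one. By \eqref{adm} with $j=0$, Proposition \ref{pr} applies in $B_r\times(t_n,\tau_0)$. Since $t_{n+1}>t_n+\frac12\theta$ and $\frac23\eta=6\alpha$, it gives
\begin{equation}\label{fail}
\PP_G(\bar\tau>t_{n+1},\ J=-1,\ \text{the step is not successful})\leqslant\gamma\,b^l.
\end{equation}

Suppose that the step is successful, and put $c':=c\mp(\omega-\omega^{(-3)})$. Since $1-2^{-3\alpha}\leqslant3\alpha$, inequalities \eqref{kept} and \eqref{succ} give, at time $t_{n+1}$,
$$|u-c'|\leqslant\omega^{(-3)}\quad\text{in}\quad B_{r/4},$$
$$|u-c'|\leqslant\omega^{(j)}+\omega-\omega^{(-3)}\leqslant\omega^{(j+3)}\quad\text{in}\quad B_{2^jr}\cap\mathcal B,\quad j\geqslant0.$$
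It follows that $|u-c'|\leqslant\omega^{(i-3)}$ in $B_{2^{i-8}r}\cap\mathcal B$ for all $i\geqslant0$: use the first inequality for $i\leqslant6$, and the second with $j=i-6$ for $i>6$. Thus $u(\cdot,t_{n+1})$ is enclosed by $(c',\omega^{(-1)},2^{-8}r)$.

Let $\omega_{n+1}:=\omega^{(-1)}$, and let $c_{n+1}$ be the point of $[-1,1]$ nearest to $c'$. Then $|c_{n+1}|+\omega_{n+1}\leqslant2(|c|+\omega)$. By \eqref{rn},
$$r_{n+1}^p\leqslant2^{m-1}\lambda\,r^p=(2^{-8}r)^p,$$
so (a) holds for $n+1$.

Suppose that the step is not successful. By \eqref{kept}, $u(\cdot,t_{n+1})$ is enclosed by $(c,\omega^{(J+3)},2^{J+1}r)$. Let $c_{n+1}:=c$ and $\omega_{n+1}:=\min(4,\omega^{(J+3)})$. Then
$$r_{n+1}^p\leqslant\lambda\,2^{\alpha(J+3)(\bar p-2)}r^p\leqslant(2^{J+1}r)^p,$$
and again (a) holds for $n+1$.

In both cases $c_{n+1}$ and $\omega_{n+1}$ are $\mathcal F_{t_{n+1}}$-measurable, and $\omega_{n+1}\geqslant2^{-\alpha}\omega$. By \eqref{kept}, the oscillation in (b) is at most $\min(2,2\omega^{(J+1)})\leqslant4\omega_{n+1}$.

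\smallskip
\emph{Step 4: the moment bound.} Since $\alpha q=\Lambda$ and $l=\Lambda+1$, estimates \eqref{tail} and \eqref{fail} give
\begin{equation}\label{step}
\E_G\Big(\Big(\frac{\omega_{n+1}}\omega\Big)^q\one_{\{\bar\tau>t_{n+1}\}}\Big)\leqslant2^{-\Lambda}+\gamma b^l\Big(2^{2\Lambda}+\sum_{j\geqslant0}2^{\Lambda(j+3)-jl}\Big)\leqslant2^{-\Lambda}+\gamma b^l.
\end{equation}
The last constant $\gamma$ depends only on the data. Fix $b$ so that $\gamma b^l\leqslant2^{-\Lambda}$. The right-hand side of \eqref{step} is then at most $2^{1-\Lambda}=\lambda^{N+2}$. Multiplying by $\omega^q\,\PP(G)$ and summing over the countably many events $G$, we obtain (c) for $n+1$.
\end{proof}

\subsection{Proof of Theorem \ref{th1} Concluded}

All constants are now determined by the data. By \eqref{rn} and the lower bound on $\omega_n$,
$$r_n^p\geqslant\theta_0\eta^{p-2}(\lambda/2)^n\geqslant\theta_0\eta^{p-2}\lambda^{pn}.$$
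So both $r_n$ and $t_{n+1}-t_n$ are at least $\gamma^{-1}\lambda^n$. Given $n$ and $t'\in[1,2]$, take $\hat t:=t'+\theta_0\lambda^n$, so that $t_n=t'$. Parts (b) and (c) of Lemma \ref{iter} give
\begin{equation}\label{cyl}
\E\Big(\one_{G_0}\Big(\osc_{B_\rho(x_0)\times(t',t'+\rho)}u\Big)^q\Big)\leqslant\gamma\rho^{N+2},\qquad x_0\in B_1(0),\quad t'\in[1,2],
\end{equation}
for $\rho=\gamma^{-1}\lambda^n$. By monotonicity and the bound $|u|\leqslant1$, this extends to all $\rho\in(0,1]$.

For each $i\geqslant0$ choose a family $\mathcal Q_i$ of at most $\gamma2^{(N+1)i}$ such cylinders with $\rho=2^{-i}$, so that any two points of $B_1(0)\times(1,2)$ at distance at most $2^{-i-2}$ lie in a common cylinder. By \eqref{cyl},
$$Y:=\sum_{i\geqslant0}2^{\frac i2}\sum_{Q\in\mathcal Q_i}\big(\osc_Qu\big)^q\qquad\text{satisfies}\qquad\E(\one_{G_0}Y)\leqslant\gamma.$$
For every $Q\in\mathcal Q_i$ we have $\osc_Qu\leqslant Y^{1/q}2^{-i/(2q)}$. Put $\beta:=\frac1{2q}$. Then almost surely on $G_0$ the function $u$ has a continuous representative in $B_1(0)\times(1,2)$, with $[u]_{C^\beta}\leqslant\gamma(1+Y^{1/q})$. This proves \eqref{mom}.

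In the general case let $\mathcal K\subset\Omega_T$ be compact, and let $\mathcal K'\subset\Omega_T$ be a compact neighbourhood of $\mathcal K$. By Lemma \ref{bdd} of Appendix B, the events
$$G_K:=\big\{\|u\|_{L^\infty(\mathcal K')}\leqslant K,\ \|\varphi\|_{L^s(\mathcal K')}\leqslant K\big\},\qquad K=1,2,\dots,$$
cover the probability space up to a null set. For $\rho\leqslant1$ consider
$$\tilde u(x,t):=K^{-1}u\big(x'+\rho x,\ t'+K^{2-\bar p}\rho^pt\big).$$
With the correspondingly rescaled Brownian motions, $\tilde u$ solves an equation \eqref{eq}, \eqref{str} with the same data and with $\tilde\varphi=\rho^pK^{1-\bar p}\varphi$. On $G_K$ we have $\|\tilde\varphi\|_{L^s}\leqslant\gamma(K)\rho^\kappa$ on the image of $\mathcal K'$. So, for $\rho$ small, we can cover $\mathcal K$ by finitely many non-random copies of $B_1(0)\times(1,2)$, for each of which the event $G_0$ contains $G_K$. By \eqref{mom}, $u\in C^\beta(\mathcal K)$ almost surely on $G_K$. Letting $K\to\infty$ and exhausting $\Omega_T$ completes the proof. \qed

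\section{The Singular Case, Proof of Theorem \ref{th2}}\label{sec:ex}

Let $1<p<2$. The function
$$U(y):=\int_0^y(1+\xi^2)^{-\frac1{2-p}}\,d\xi$$
is odd, increasing and bounded, and $\int_\R|y|\,U'\,dy<\infty$. It satisfies
\begin{equation}\label{U}
(U')^{2-p}=\frac1{1+y^2},\qquad\big((U')^{p-1}\big)'=-\frac{2(p-1)}{2-p}\,yU'.
\end{equation}
For $x\in\R^N$ and $z\ne0$ put $y:=x_1|z|^{-2/p}$ and
$$F(x,z):=U(y),\qquad V(x,z):=-\frac2p\,\frac{y\,\sign z}{\sqrt{1+y^2}},\qquad a:=K_1+\frac12V^2,\qquad K_1:=\frac{(2-p)^2}{2p^2(p-1)}.$$
Set $F(x,0):=U(\infty)\sign x_1$ and $V(x,0):=0$. The coefficients $V$ and $a$ are bounded.

For $z\ne0$ we have $|DF|=\partial_{x_1}F=|z|^{-2/p}U'$. Using \eqref{U}, we compute
\begin{equation}\label{Fz}
F_z=-\frac2{pz}\,yU'=V\,|DF|^{\frac p2}
\end{equation}
and
\begin{equation}\label{Fzz}
\frac12F_{zz}=\frac1{z^2}\Big[\frac2{p^2}(y^2U')'-\frac{2-p}{p^2}\,yU'\Big]=\frac1{z^2}\,\partial_y\big[a\,(U')^{p-1}\big]=\dv\big(a\,|DF|^{p-2}DF\big).
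\end{equation}

Let $W$ be a real Brownian motion with $W_0=0$, and define
$$u(x,t):=F(x,W_t).$$
This process is bounded and adapted, and it has continuous paths in $L^2_{loc}(\R^N)$. For $z\ne0$,
$$\int_\R|DF|^p\,dx_1=\gamma\,|z|^{-\frac{2(p-1)}p},\qquad\text{and}\qquad\frac{2(p-1)}p<1.$$
Hence $\E\int_0^T\!\int_B|Du|^p\,dx\,dt<\infty$ for every ball $B$.

To verify the equation, let $\zeta\in C^1_0(\R^N)$ and $H(z):=\int F(x,z)\zeta\,dx$. The function $H$ is continuous, and it is smooth away from $0$. By \eqref{Fz},
$$|H'(z)|\leqslant\gamma(\zeta)\,|z|^{\frac2p-1}\to0\quad\text{as }z\to0.$$
Since $\int_\R|DF|\,dx_1=2U(\infty)$ and $p-1<1$, identity \eqref{Fzz} and H\"older's inequality give
$$|H''(z)|\leqslant\gamma\int|DF|^{p-1}|D\zeta|\,dx\leqslant\gamma(\zeta),\qquad z\ne0.$$
Thus $H\in C^{1,1}(\R)$, and It\^o's formula applies to $H(W_t)$ with no local time term. It shows that, in the sense of distributions,
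$$du=\dv\big(a(x,W_t)|Du|^{p-2}Du\big)\,dt+V(x,W_t)\,|Du|^{\frac p2}\,dW.$$
Since $a-\frac12V^2=K_1$, conditions \eqref{str} hold with $m=1$ and $f=\varphi=0$. The mollification argument of Section \ref{sec:sol} applies, because $u$ is bounded, and gives \eqref{ent}.

Almost surely there is $t_0\in(0,T)$ with $W_{t_0}=0$. As $t\to t_0$, we have $u(x,t)\to U(\infty)\sign x_1$, locally uniformly in $\{x_1\ne0\}$. So the essential oscillation of $u$ equals $2U(\infty)$ in every neighbourhood of every point of $\{x_1=0\}\times\{t_0\}$. \qed

\section{Appendix A. Proof of Theorems \ref{th3}, \ref{th4}}

We use the variables and notation of Section \ref{sec:dg}.

\subsection{Proof of Theorem \ref{th3}}

Take $(a,\rho)=(0,1)$ and variant (I), and put $z_i:=\E(X_i^*)^{1/2}$. Since $a_i\leqslant\frac19$ and $\rho_{i+1}\geqslant\frac34$, the left-hand side of \eqref{har} is at most $\gamma z_i$ for every $i$.

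By \eqref{dom} and Lemma \ref{leng},
\begin{equation}\label{zi}
z_i\leqslant\gamma^{i+1}\Big(\E I_0^{\frac12}+\E(S_i^*)^{\frac12(1-\frac1s)}\Big).
\end{equation}
As $I_0\leqslant1$, we get $z_0\leqslant\gamma$. Now we use that the cylinder is thin. From $S_{i+1}^*\leqslant|B_1|\,b$ and \eqref{gain},
$$(S_{i+1}^*)^{1-\frac1s}=(S_{i+1}^*)^\epsilon\,(S_{i+1}^*)^{\frac N{N+p}}\leqslant\gamma^{i+1}b^\epsilon X_i^*.$$
Inserting this into \eqref{zi} gives
$$z_{i+1}\leqslant\gamma^{i+1}\big(\E I_0^{\frac12}+b^{\frac\epsilon2}z_i\big).$$
By induction, $z_n\leqslant\gamma(n)\big(\E I_0^{1/2}+b^{n\epsilon/2}\big)$. Choosing $n\geqslant2l/\epsilon$ proves \eqref{har}. \qed

\subsection{Proof of Theorem \ref{th4}}

Put
$$y:=b^{\frac{l+1}\epsilon},\qquad l':=2l+\frac{l+1}\epsilon.$$
The measure $S$ of Lemma \ref{dg} satisfies
$$S\leqslant81\sup_{0<t<\tau}\int_{B_{3/4}\times\{t\}}\big(v-\tfrac19\big)_+^2\,dx.$$
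In both cases (i) and (ii) we have $I_0\leqslant b^{l'}$. Markov's inequality and Theorem \ref{th3}, with $l'/2$ in place of $l$, give
$$\PP(S>y)\leqslant\gamma(l)\,y^{-\frac12}b^{\frac{l'}2}=\gamma(l)\,b^l.$$
By Lemma \ref{dg}, the probability that $S\leqslant y$ and the conclusion fails is at most $\gamma b^{-1}y^\epsilon=\gamma b^l$. Adding the two bounds and returning to the original variables proves the theorem. \qed

\section{Appendix B. Local Boundedness}

Results of the following kind are known for particular equations, see \cite{DG,DGe}. We include a proof under \eqref{str}.

\begin{lemma}\label{bdd}
Let $p\geqslant2$ and $m\geqslant1$. Every local weak solution to \eqref{eq}, \eqref{str} is almost surely locally bounded in $\Omega_T$.
\end{lemma}

\begin{proof}
It suffices to bound $u$ from above. Fix cylinders
$$Q'=B_{\rho/2}\times(t_0-\tfrac12\rho,t_0)\subset Q=B_\rho\times(t_0-\rho,t_0)\Subset\Omega_T$$
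and numbers $\Phi,K\geqslant1$. Below, $C$ depends on the data, $\rho$ and $\Phi$, but not on $K$. Let $\sigma:=t_0-\rho$. Let $\tau$ be the minimum of $t_0$ and the infimum of the times $t$ for which
$$\int_\sigma^t\!\!\int_{B_\rho}\varphi^s>\Phi\qquad\text{or}\qquad\int_\sigma^t\!\!\int_{B_\rho}u^{p_*}\one_{\{u>K\}}>1.$$
Put $\rho_i:=\frac\rho2(1+2^{-i})$ and $Q_i:=B_{\rho_i}\times(t_0-\rho_i,t_0)$. Let $\tilde Q_i$ be the analogous cylinder of size $\frac12(\rho_i+\rho_{i+1})$. Take cutoff functions $\zeta_i$ in $Q_i$, equal to $1$ in $\tilde Q_i$, and $\tilde\zeta_i$ in $\tilde Q_i$, equal to $1$ in $Q_{i+1}$. They vanish near the respective parabolic boundaries, and their derivatives are bounded by $C2^i$. Put $k_i:=K(2-2^{-i})$ and, for $t\geqslant\sigma$,
\begin{align*}
S_i(t)&:=\int_\sigma^{t\wedge\tau}\!\!\int_{B_\rho}u^{p_*}\one_{Q_i\cap\{u>k_i\}}\leqslant1,\\
X_i(t)&:=\int_{B_\rho\times\{t\wedge\tau\}}(u-k_i)_+^2\zeta_i^p\,dx+\int_\sigma^{t\wedge\tau}\!\!\int_{B_\rho}\en\,\zeta_i^p\,\one_{\{u>k_i\}}+S_i(t).
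\end{align*}

Apply Lemma \ref{ener} with $h(z)=(z-k_i)_+^2$ and $d=|u|$. The integrands on the right of \eqref{en} vanish outside $Q_i\cap\{u>k_i\}$. On that set $u\geqslant1$, and they are at most $C^{i+1}(u^{\bar p}+u\varphi)$. By \eqref{int} and H\"older's inequality,
$$X_i\preceq C^{i+1}S_i^{1-\frac1s}.$$

Next let $\tilde k_i:=\frac12(k_i+k_{i+1})$ and $w:=(\Psi(u)-\Psi(\tilde k_i))_+\tilde\zeta_i$. Recall that $\Psi(z)=\frac p{\bar p}z^{\bar p/p}$ for $z>0$. Where $u>\tilde k_i$ we have $u\leqslant2^{i+3}(u-k_i)$. Hence
$$w^{\frac{2p}{\bar p}}\leqslant4^{i+3}(u-k_i)_+^2\zeta_i^p,\qquad\int_\sigma^\tau\!\!\int_{B_\rho}|Dw|^p\leqslant C^{i+1}X_i^*.$$
Also $w\geqslant2^{-i-3}\Psi(u)$ in $Q_{i+1}\cap\{u>k_{i+1}\}$. So \eqref{emb} with $\varrho=2p/\bar p$ gives
$$S_{i+1}^*\leqslant C^{i+1}(X_i^*)^{\frac{N+p}N}.$$

Lemma \ref{geo} now shows that, for $0<y<1$,
$$\PP\Big(\sup_{Q'}u>2K\Big)\leqslant\PP\Big(\iint_Q\varphi^s>\Phi\Big)+\PP\Big(\iint_{Q\cap\{u>K\}}u^{p_*}>y\Big)+Cy^\epsilon.$$
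By \eqref{int}, the middle term tends to zero as $K\to\infty$. Letting $K\to\infty$, then $y\to0$, and then $\Phi\to\infty$, we conclude that $\sup_{Q'}u<\infty$ almost surely.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASV} A. Agresti, M. Sauerbrey, M. Veraar, A stochastic flow approach to De Giorgi--Nash--Moser estimates for SPDEs with smooth transport noise, arXiv preprint (2025).

\bibitem{BGW} S. Bruno, B. Gess, H. Weber, Optimal regularity in time and space for stochastic porous medium equations, Ann. Probab. 50 (2022).

\bibitem{CCV} L. Caffarelli, C. H. Chan, A. Vasseur, Regularity theory for parabolic nonlinear integral operators, J. Amer. Math. Soc. 24 (2011).

\bibitem{CHSL} F. M. Cassanello, E. Henriques, L. Kurki Sch\"atzler, N. Liao, Critical regularity for doubly nonlinear equations, arXiv:2612.12355 (2026).

\bibitem{CHSSY} S. Ciani, E. Henriques, M. Savchenko, I. I. Skrypnik, Y. Yevgenieva, Regularity for doubly nonlinear equations in the mixed regime, arXiv:2602.09906 (2026).

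\bibitem{DG} K. Dareiotis, M. Gerencs\'er, Local $L_\infty$-estimates, weak Harnack inequality, and stochastic continuity of solutions of SPDEs, J. Differential Equations 262 (2017).

\bibitem{DGG} K. Dareiotis, M. Gerencs\'er, B. Gess, Entropy solutions for stochastic porous media equations, J. Differential Equations 266 (2019).

\bibitem{DGe} K. Dareiotis, B. Gess, Supremum estimates for degenerate, quasilinear stochastic partial differential equations, Ann. Inst. Henri Poincar\'e Probab. Stat. 55 (2019).

\bibitem{DMH} A. Debussche, S. de Moor, M. Hofmanov\'a, A regularity result for quasilinear stochastic partial differential equations of parabolic type, SIAM J. Math. Anal. 47 (2015).

\bibitem{DiB} E. DiBenedetto, Degenerate Parabolic Equations, Springer, New York, 1993.

\bibitem{Ge} B. Gess, Random attractors for stochastic porous media equations perturbed by space-time linear multiplicative noise, Ann. Probab. 42 (2014).

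\bibitem{GSV} U. Gianazza, M. Surnachev, V. Vespri, A new proof of the H\"older continuity of solutions to $p$-Laplace type parabolic equations, Adv. Calc. Var. 3 (2010).

\bibitem{HWW} E. P. Hsu, Y. Wang, Z. Wang, Stochastic De Giorgi iteration and regularity of stochastic partial differential equations, Ann. Probab. 45 (2017).

\bibitem{Le} E. Lenglart, Relation de domination entre deux processus, Ann. Inst. H. Poincar\'e Sect. B 13 (1977).

\bibitem{PV} M. M. Porzio, V. Vespri, H\"older estimates for local solutions of some doubly nonlinear degenerate parabolic equations, J. Differential Equations 103 (1993).

\bibitem{RY} D. Revuz, M. Yor, Continuous Martingales and Brownian Motion, 3rd ed., Springer, Berlin, 1999.

\bibitem{S} I. I. Skrypnik, On the H\"older continuity of signed solutions to doubly nonlinear parabolic equations in the mixed degenerate/singular cases, arXiv:2602.14800 (2026).

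\bibitem{VV} V. Vespri, M. Vestberg, An extensive study of the regularity of solutions to doubly singular equations, Adv. Calc. Var. 15 (2022).

\end{thebibliography}

\end{document}
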